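# Uniqueness and non-uniqueness for inclusions in optical tomography with finitely many measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of piecewise constant diffusion and absorption coefficients, together with their jump sets, from finitely many steady-state boundary measurements. The medium consists of disjoint inclusions of unknown number, shapes and values in a known background. In every dimension, two measurements on an arbitrary open part of the boundary determine such a medium with probability one, provided the interfaces across which the diffusion jumps are real-analytic. No finite-dimensional ansatz, a priori bound or definiteness condition is needed. For $C^{2,\alpha}$ interfaces with a priori bounds, finitely many fixed fluxes determine all media simultaneously. Both results also hold for the inverse conductivity problem. Finally, we answer the one-measurement question for that problem in the plane in the negative: for every current and every known contrast, two different analytic Jordan domains produce the same boundary voltage.

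**Key words.** Optical tomography, inverse inclusion problem, finitely many measurements, monotonicity, localized potentials, non-uniqueness.

**AMS subject classifications.** 35R30, 78A46, 35J25, 30C62.

## 1. Introduction

This paper concerns the equation
$$-\nabla\cdot(\sigma\nabla u)+qu=0\quad\text{in }\Omega \tag{1.1}$$
of steady-state diffuse optical tomography, with photon density $u$, diffusion $\sigma$ and absorption $q$. We ask how many pairs of Cauchy data are needed to find piecewise constant $\sigma$ and $q$ when their jump sets are unknown. For $q=0$ this is the inverse inclusion problem of electrical impedance tomography.

We prove three results.

1. **Two measurements suffice almost surely** (Theorem 4.3). One fixed flux and one Gaussian flux determine the number, shapes and values of the inclusions, in the class of all media whose diffusion jumps only across analytic interfaces.
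2. **Finitely many measurements suffice uniformly** (Theorem 4.4). For a class of $C^{2,\alpha}$ inclusions with a priori bounds, finitely many terms of any complete sequence of fluxes determine every member of the class.
3. **No single measurement determines all inclusions** (Theorem 5.5). In the planar conductivity problem, uniqueness fails for every current and every known contrast, even for one simply connected inclusion with analytic boundary.

Smooth coefficients in (1.1) cannot be separated by boundary data [7]. With the full Neumann-to-Dirichlet operator, Isakov [16] proved uniqueness for conductivity inclusions, and Harrach [13] proved it for piecewise constant $\sigma$ and piecewise analytic $q$. Our starting point is the work of Meftahi [19], who obtained Lipschitz stability from the full operator in a known finite-dimensional space, under a definiteness condition when both coefficients vary. His computations use only five fluxes, and he leaves the recovery of the jump sets open.

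The question whether one measurement determines an inclusion goes back at least to Friedman and Isakov [11]. Global uniqueness with one or two measurements is known for special shapes, such as convex polyhedra [11, 9], polygons [25] and balls [18]. For general shapes there are local results [10, 5], and results that exploit non-analyticity of the interface [4]. The general one-measurement problem is listed as open in [26].

For finite-dimensional models, finitely many measurements suffice [3], and so do few random ones [2, 28]. Harrach [14] recently showed that one Gaussian current determines all conductivities that are piecewise polynomial on polyhedral subdivisions. These results concern finite-dimensional families or countable unions of them. To our knowledge, Theorems 4.3 and 4.4 are the first global uniqueness results with finitely many measurements for smooth inclusions of arbitrary shape.

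The two-measurement theorem compares two rates. A Rellich identity shows that the analytic media compatible with the first measurement locally have $\varepsilon$-entropy at most an arbitrarily small multiple of $|\log\varepsilon|^d$. Quantitative localized potentials show that a wrong shape matches the second measurement up to $\varepsilon$ with probability at most $\exp(-c|\log\varepsilon|^d)$.

Several ingredients come from earlier work. Monotonicity and localized potentials are used as in [12, 13, 19], and the quantitative Runge argument follows Rüland and Salo [21]. Comparing covering numbers with small-ball probabilities is standard in embedding theory [23]. Lemma 4.2 adapts Novikov's orthogonality method, see [17]. The counterexample is a nonlinear relative of Sakai's Jordan domains with equal harmonic moments [22], and uses conformal maps with rational derivative, which are familiar from Hele-Shaw flow [27].

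Section 2 fixes the setting. Section 3 treats Runge approximation and localized potentials. Section 4 proves the two uniqueness theorems, and Section 5 constructs the counterexample. Section 6 lists what remains open.

## 2. Problem formulation

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded domain with smooth connected boundary, and let $\Gamma\subset\partial\Omega$ be nonempty and open. The background values are $\sigma=1$ and $q=q_0$. We treat two settings together.

* **(O)** All absorption values are positive, and $X=L^2(\Gamma)$.
* **(C)** All absorption values are zero, and $X$ consists of the functions in $L^2(\Gamma)$ with mean zero. Solutions are normalized to have mean zero on $\Gamma$.

Elements of $X$ are extended by zero to $\partial\Omega$. Fix $\alpha\in(0,1)$.

**Definition 2.1.** A *medium* $m=(\sigma,q)$ is given by finitely many domains $D_j\Subset\Omega$ with disjoint closures and connected $C^{2,\alpha}$ boundaries, and by constants $c_j=(\sigma_j,q_j)\ne(1,q_0)$ with $\sigma_j>0$. With $D=\bigcup D_j$, we require that $\Omega\setminus\overline D$ is connected. The coefficients equal $c_j$ in $D_j$ and $(1,q_0)$ elsewhere.

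We call $D_j$ *scattering* if $\sigma_j\neq1$, and *absorbing* otherwise. The set of all media is $\mathcal M$. The subset whose scattering inclusions have real-analytic boundaries is $\mathcal M_a$.

For $g\in X$, let $u=u_m^g\in H^1(\Omega)$ solve
$$a_m(u,\varphi):=\int_\Omega(\sigma\nabla u\cdot\nabla\varphi+qu\varphi)\,dx=\int_\Gamma g\varphi\,ds\quad\text{for all }\varphi\in H^1(\Omega).$$
The Neumann-to-Dirichlet operator is $\Lambda(m)g=u_m^g|_\Gamma$. It is self-adjoint on $X$. Our inverse problem is to find $m$ from finitely many functions $\Lambda(m)g_i$.

The weak formulation gives, with $u=u_m^g$ and $u'=u_{m'}^{g'}$,
$$\langle g',(\Lambda(m')-\Lambda(m))g\rangle=\int_\Omega(\sigma-\sigma')\nabla u\cdot\nabla u'+(q-q')uu'. \tag{2.1}$$
We also use the monotonicity estimate [19, Lemma 4.1]. With $u=u^g_{m'}$, it reads
$$\int_\Omega\frac{\sigma'}{\sigma}(\sigma-\sigma')|\nabla u|^2+\frac{q'}{q}(q-q')|u|^2\le\langle \bar g,(\Lambda(m')-\Lambda(m))g\rangle\le\int_\Omega(\sigma-\sigma')|\nabla u|^2+(q-q')|u|^2. \tag{2.2}$$
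In (C) the absorption terms are omitted. Complex $g$ are handled through their real and imaginary parts.

**Definition 2.2.** A *chart* consists of the analytic boundaries $\Sigma_1,\dots,\Sigma_J$ of the inclusions of some medium, a type (scattering or absorbing) for each $j$, and disjoint tubular neighborhoods
$$\{x+t\nu_j(x):x\in\Sigma_j,\ |t|\le\rho\}\subset\Omega .$$
Given a chart and $M>0$, the associated *basic family* $\mathcal K$ consists of the media of the given types with $\partial D_j=\{t=h_j(x)\}$, where
$$|h_j|\le\rho-M^{-1},\qquad\|h_j\|_{C^{2,\alpha}}\le M.$$
We also require that all $\sigma_j$, and in (O) all $q_j$, lie in $[M^{-1},M]$, and that $|\sigma_j-1|\ge M^{-1}$ or $|q_j-q_0|\geq M^{-1}$ according to the type. A *bounded class* is a subset of a finite union of basic families.

We give $\mathcal K$ the topology of convergence of $h_j$ in $C^2$ and of $c_j$. Then $\mathcal K$ is compact. Countably many basic families cover $\mathcal M$, because a defining function of $\partial D_j$ can be approximated in $C^2$ by polynomials with rational coefficients.

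We use the standard regularity theory for transmission problems, which follows from [1] and [20, Chapter 6] after flattening and reflection. Near the inclusions, $u_m^g$ is $C^2$ up to each side of each interface, with norm at most $C\|g\|$ uniformly on $\mathcal K$. It is analytic up to each side of an analytic interface. For sources in $L^p$, the corresponding $W^{2,p}$ estimates hold on each side.

By (2.1), it follows that on $\mathcal K$
$$\|\Lambda(m)-\Lambda(m')\|\le C\sum_j\big(\|h_j-h_j'\|_{L^1}+|c_j-c_j'|\big). \tag{2.3}$$
If $m\to m_*$ in $\mathcal K$, the solutions converge in $H^1$. By the $C^2$ bounds, their one-sided values and gradients then converge uniformly at corresponding interface points.

**Definition 2.3.** A centered Gaussian measure $\mathbb P$ on $X$ is *admissible* if its Cameron–Martin space $\mathcal H$ contains $X_s=H^s_0(\Gamma)\cap X$ for some integer $s\ge1$.

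The inclusion $X_s\subset\mathcal H$ is continuous by the closed graph theorem. An example is the law of the orthogonal projection onto $X$ of $\sum n^{-1}\xi_n\phi_n$. Here the $\phi_n$ are the Laplace–Beltrami eigenfunctions of $\partial\Omega$ and the $\xi_n$ are independent standard normal variables. We fix an admissible $\mathbb P$.

## 3. Runge approximation and localized potentials

Let $\mathcal G_mf$ solve (1.1) with right-hand side $f$ and zero flux. In setting (C), all sources and functionals in this section annihilate constants, and approximation is understood up to one additive constant. This is harmless, since only gradients then occur in (2.1) and (2.2).

### 3.1. Runge approximation

**Lemma 3.1.** Let $m\in\mathcal M$, and let $O$ be open with $D\subset O\Subset\Omega$. Let $G$ be the component of $\Omega\setminus\overline O$ adjacent to $\partial\Omega$, and let $S\Subset G$. There is $C$ such that for all $f\in L^2(S)$ and $0<\varepsilon<1/2$, some $g\in X_s$ satisfies
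$$\|u_m^g-\mathcal G_mf\|_{H^1(O)}\le\varepsilon\|f\|_{L^2},\qquad\|g\|_{H^s}\le\varepsilon^{-C}\|f\|_{L^2}.$$

*Proof.* For $F\in H^1(O)^*$, let $w$ solve $a_m(w,\varphi)=F(\varphi|_O)$ for all $\varphi$. Then
$$F(u_m^g)=\int_\Gamma gw,\qquad F(\mathcal G_mf)=\int_Sfw .$$
The function $w$ solves $-\Delta w+q_0w=0$ in $G$ and has zero flux on $\partial\Omega$. Interior Hölder stability for the Cauchy problem [6] gives
$$\|w\|_{L^2(S)}\le C\|w\|_{H^{1/2}(\Gamma')}^{\vartheta}\|w\|_{H^1(\Omega)}^{1-\vartheta}$$
for a small ball $\Gamma'\Subset\Gamma$ and some $\vartheta\in(0,1)$.

Both $\|w\|_{H^1(\Omega)}$ and $\|w\|_{H^1(\partial\Omega)}$ are at most $C\|F\|$. Interpolating between $H^{-s}(\Gamma')$ and $H^1(\Gamma')$ and using Young's inequality, we obtain
$$|F(\mathcal G_mf)|\le\|f\|\Big(\varepsilon\|F\|+\varepsilon^{-C}\sup_{\|g\|_{X_s}\le1}|F(u_m^g)|\Big).$$
The right-hand side is the support function of the closed convex set
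$$\{v+u^g_m|_O:\ \|v\|_{H^1(O)}\le\varepsilon\|f\|,\ \|g\|_{X_s}\le\varepsilon^{-C}\|f\|\}.$$
By the Hahn–Banach theorem, this set contains $\mathcal G_mf|_O$. ∎

**Corollary 3.2.** For each $j$, let $v_j$ solve $-\sigma_j\Delta v_j+q_jv_j=0$ near $\overline{D_j}$. Then there are $g_n\in X_s$ such that $u_m^{g_n}\to v_j$ in $C^1(\overline{D_j})$ for all $j$.

*Proof.* Fix $p>d$. By the trace theorem, the $v_j$ extend to a compactly supported function $v$ that is $W^{2,p}$ outside $D$ and satisfies the transmission conditions. Thus $v=\mathcal G_mf$, where $f\in L^p$ vanishes in $D$.

Approximate $f$ in $L^p$ by sources $\tilde f$ compactly supported in $\Omega\setminus\overline D$. Then $\mathcal G_m\tilde f$ approximates $v$ in each $C^1(\overline{D_j})$. Apply Lemma 3.1 to $\tilde f$, with $O$ a thin neighborhood of $\overline D$, and use local regularity. ∎

### 3.2. Quantitative localized potentials

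We need a large linear space of solutions that are all localized in the same place.

**Lemma 3.3.** Let $0<\rho_0<\rho_1$, and let $\omega\subset\{\rho_0<|x|<\rho_1\}$ be nonempty and open. There are $c,C>0$ with the following property. For all large $n$ there is a complex space $V_n$ of solutions of $-\Delta v+q_0v=0$ in $\mathbb R^d\setminus\{0\}$, with zero spherical means, such that $\dim V_n\ge cn^{d-1}$ and, for $v\in V_n$,
$$\|v\|_{H^1(\rho_1<|x|<2\rho_1)}\le e^{-cn}\|v\|_{L^2(\omega)},\qquad\|v\|_{H^1(\rho_0<|x|<2\rho_1)}\le e^{Cn}\|v\|_{L^2(\omega)}.$$

*Proof.* Write $z=x_1+ix_2$ and $y=(x_3,\dots,x_d)$. After scaling, rotating and shrinking $\omega$, we may assume that $\rho_1=1$ and $|z|/|x|^2\ge e^{3\gamma}$ on $\omega$, with $\gamma>0$. Put $N=\lfloor\delta n\rfloor$, where $\delta>0$ will be small.

Let $W_N$ be the span of the monomials $z^k|z|^{2l}y^\beta$ with $k\ge n$ and total degree at most $n+N$. The Laplacian maps $W_N$ into $W_{N-2}$. Its kernel therefore has dimension at least
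$$\dim W_N-\dim W_{N-2}=\binom{N+d-1}{d-1}.$$
An element of the kernel is a sum of harmonic polynomials $z^np_l$, $n\le l\le n+N$, where $p_l$ is homogeneous of degree $l-n$. Associate with it
$$v=\sum_l\kappa_l(|x|^2)|x|^{2-d-2l}z^np_l(x),\qquad\kappa_l(r^2)=\frac{\int_0^\infty t^{l+d/2-2}e^{-t-q_0r^2/(4t)}\,dt}{\int_0^\infty t^{l+d/2-2}e^{-t}\,dt}.$$
By the integral formula for the Bessel function $K_{l+d/2-1}$, these are solutions. They form $V_n$. Note that $|\kappa_l|\le1$ in the right half-plane and that $\kappa_l(1)\ge1/2$ for large $l$.

Normalize by $\max_l\sup_{\mathbb S^{d-1}}|p_l|=1$, and write $v=(z/|x|^2)^na(x)$. By the Bernstein–Walsh inequality, the $p_l$, and hence $a$, are bounded by $e^{CN}$ on a fixed complex neighborhood $\mathcal N$ of $\{\rho_0\le|x|\le2\}$.

For $\eta>0$, the same polynomial inequality shows that a maximizing $p_l$ has $L^2$ norm at least $e^{-C_\eta N}$ on $\mathbb S^{d-1}\cap\{|z|>e^{-\eta}\}$. Spherical harmonics of different degrees are orthogonal, so
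$$\|a\|_{L^2(\mathbb S^{d-1})}\ge\|v\|_{L^2(\mathbb S^{d-1})}\ge\tfrac12e^{-\eta n-C_\eta N}.$$
The two-constants theorem for holomorphic functions gives
$$\|a\|_{L^2(\mathbb S^{d-1})}\le C\|a\|^{\vartheta}_{L^2(\omega)}\sup_{\mathcal N}|a|^{1-\vartheta}$$
with a fixed $\vartheta\in(0,1)$.

Choose first $\eta$ and then $\delta$ small. Then $\|a\|_{L^2(\omega)}\ge e^{-\gamma n}$, so $\|v\|_{L^2(\omega)}\ge e^{2\gamma n}$. On $1\le|x|\le2$ we have $|v|+|\nabla v|\le Cne^{CN}\le e^{\gamma n}$. On $\rho_0\le|x|\le2$ the same quantity is at most $e^{Cn}$. ∎

**Proposition 3.4.** Let $m\ne m'$ belong to $\mathcal M$, and let $s_1\ge s_2\ge\dots$ be the singular values of $T=\Lambda(m')-\Lambda(m):\mathcal H\to X$. Then all $s_i$ are positive. If $D\ne D'$, there is $C=C(m,m')$ such that
$$s_i\ge\exp(-Ci^{1/(d-1)})\quad\text{for all }i. \tag{3.1}$$

*Proof.* Suppose that $D\ne D'$. Put $O=D\cup D'$, and let $G$ be as in Lemma 3.1. If $\partial G\cap\Omega\subset\overline D\cap\overline{D'}$, then $G$ is open and closed in each of the connected sets $\Omega\setminus\overline D$ and $\Omega\setminus\overline{D'}$. This forces $D=D'$. So, after exchanging the media if necessary, there is a point in $(\partial G\cap\partial D_j)\setminus\overline{D'}$ for some $j$.

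Place the origin in $G$ close to that point. Choose radii such that

* $\overline{B_{2\rho_0}}\subset G$ and $\omega:=B_{\rho_1}\cap D_j\neq\emptyset$;
* $\overline{B_{2\rho_1}}\subset\Omega$ meets no inclusion of either medium other than $D_j$.

Let $\chi$ be a radial cutoff supported in $\rho_0<|x|<2\rho_1$ and equal to one on $2\rho_0\le|x|\le\rho_1$. For $v\in V_n$ with $\|v\|_{L^2(\omega)}=1$, we have $\chi v=\mathcal G_{m'}(f_0+f_1)$, where
$$\operatorname{supp}f_0\subset\overline{B_{2\rho_0}},\qquad\|f_0\|\le e^{Cn},\qquad\|f_1\|\le Ce^{-cn}.$$
Both sources have mean zero.

Apply Lemma 3.1, with exponentially small $\varepsilon$, to the sources $f_0$ of an $L^2(\omega)$-orthonormal basis of $V_n$. This gives a linear map $v\mapsto g$ such that, for normalized $v$ and $u=u^g_{m'}$,
$$\|g\|_{\mathcal H}\le e^{Cn},\qquad\|u\|_{L^2(\omega)}\ge\tfrac12,\qquad\|u\|_{H^1(O\setminus\overline\omega)}\le Ce^{-cn}.$$
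Both outer expressions in (2.2) now have the form
$$\int_\omega\big(\beta_1|\nabla u|^2+\beta_0|u|^2\big)+O(e^{-cn}),$$
where the constants $\beta_1$ and $\beta_0$ have the signs of $\sigma_j-1$ and $q_j-q_0$.

If $\sigma_j=1$, this gives $|\langle\bar g,Tg\rangle|\ge c$. If $\sigma_j\ne1$, fix a small $\eta$. By compactness of the Sobolev embedding, $\|u\|_{L^2(D_j)}\le\eta\|u\|_{H^1(D_j)}$ on a subspace whose codimension is bounded independently of $n$. On that subspace the gradient term dominates, and again $|\langle\bar g,Tg\rangle|\ge c$.

Hence $\|Tg\|\ge e^{-Cn}\|g\|_{\mathcal H}$ on a space of dimension at least $cn^{d-1}$. The min–max principle proves (3.1).

If $D=D'$, the values differ on some $D_j$. Corollary 3.2 provides spaces of fluxes of arbitrarily large dimension on which $\|u\|_{H^1(D\setminus D_j)}$ is an arbitrarily small multiple of $\|u\|_{L^2(D_j)}$. The preceding argument with $\omega=D_j$ shows that $T$ has infinite rank. ∎

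## 4. Simultaneous recovery of diffusion, absorption and jump sets

### 4.1. Nearby media with the same data

Fix a basic family $\mathcal K$, a medium $m_*\in\mathcal K$ and a flux $g$. Let $m,m'\in\mathcal K$ satisfy $\Lambda(m)g=\Lambda(m')g$, and let $u,u'$ be the corresponding solutions. The interfaces are graphs in one chart, so $\Omega\setminus\overline{D\cup D'}$ is connected. Unique continuation gives
$$u=u'\quad\text{outside }D\cup D'. \tag{4.1}$$
Fix $j$, and write $\Sigma=\Sigma_j$ and $e=h_j'-h_j$. The sets $D_j\cap D_j'$ and $D_j\cup D_j'$ are images of a fixed smooth domain under uniformly bi-Lipschitz maps. Superscripts $+$ and $-$ denote exterior and interior values.

**Lemma 4.1 (scattering inclusions).** Let the $j$-th inclusion be scattering. Let $b$ be the exterior normal derivative of $u^g_{m_*}$ on its boundary, regarded as a function on $\Sigma$. For every $\eta>0$ there is $C$ such that, whenever $m,m'$ as above are close enough to $m_*$,
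$$\int_\Sigma b^4|\nabla e|^2\le\eta\|\nabla e\|_{L^2}^2+C\big(\|e\|^2_{L^2}+|c_j-c_j'|^2\big).$$

*Proof.* Put $I=D_j\cap D_j'$ and $z=u'-u\in C^2(\overline I)$. Over $x\in\Sigma$ lie a point of $\partial D_j$ with normal $\nu$ and a point of $\partial D_j'$ with normal $\nu'$. The difference $p=\nu'-\nu$ satisfies
$$c|\nabla e|-C|e|\le|p|\le C(|\nabla e|+|e|). \tag{4.2}$$
At the outer of the two points, (4.1) shows that $u=u'$ and that the two exterior gradients have a common value $E$. The transmission conditions read
$$\nabla u^-=\nabla u^++\kappa(\nabla u^+\cdot\nu)\nu,\qquad\kappa=\sigma_j^{-1}-1,$$
and similarly for $u'$. Use the one-sided $C^2$ bounds along the segment between the two points. At the inner point, which lies on $\partial I$, we obtain $|z|\le C|e|$ and
$$\nabla z=\kappa\big[(E\cdot\nu')\nu'-(E\cdot\nu)\nu\big]+O(|e|+|c_j-c_j'|).$$
Write the exterior gradient of $u_{m_*}^g$ as $a+b\nu_*$, with $a$ tangential. Since $p\perp\nu+\nu'$, we have $p\cdot\nu_*=o(|p|)$ as $m,m'\to m_*$. Thus, uniformly on $\partial I$,
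$$\nabla z=\kappa\big[bp+(a\cdot p)\nu_*\big]+o(|p|)+O(|e|+|c_j-c_j'|). \tag{4.3}$$

Put $\delta=\|e\|_{L^2}+|c_j-c_j'|$. In $I$ we have $\Delta z=(q_j/\sigma_j)z+O(|c_j-c_j'|)$. Green's formula and Friedrichs' inequality give
$$\|z\|^2_{H^1(I)}+\|\Delta z\|_{L^2(I)}^2\le C\delta(\|p\|_{L^2}+\delta).$$
Choose a fixed $C^1$ vector field $V$ equal to $b^2\nu_*-ba$ on the $j$-th interface of $m_*$. With $n$ the outer normal of $I$, the Rellich identity is
$$\int_{\partial I}(V\cdot n)|\nabla z|^2-2(V\cdot\nabla z)\partial_nz=\int_I(\operatorname{div}V)|\nabla z|^2-2\nabla z\cdot DV\nabla z-2(V\cdot\nabla z)\Delta z .$$
The right-hand side is at most $C\delta(\|p\|_{L^2}+\delta)$.

On the left, $n=\nu_*+o(1)$ almost everywhere, and $V\cdot[bp+(a\cdot p)\nu_*]=o(|p|)$. By (4.3), the leading part of the integrand is
$$\kappa^2b^2\big(b^2|p|^2+(a\cdot p)^2\big).$$
Therefore
$$\int_\Sigma b^4|p|^2\le o(1)\|p\|_{L^2}^2+C\delta(\|p\|_{L^2}+\delta).$$
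Now use (4.2) and Young's inequality. ∎

**Lemma 4.2 (absorbing inclusions).** Let the $j$-th inclusion be absorbing, and let $u_{m_*}^g>0$ on its closure. If $m,m'$ as above are close enough to $m_*$, then
$$\|e\|_{L^3(\Sigma)}\le C|q_j-q_j'|.$$

*Proof.* Let $\|e\|_{C^1}\le\eta$, and put $f=|e|e$. If $|e(y)|\le|e(x)|$, then
$$|f(x)-f(y)|\le C|e(x)|\min(|e(x)|,\eta|x-y|).$$
Integrating the square against $|x-y|^{-d}$ gives $\|f\|^2_{H^{1/2}(\Sigma)}\le C\eta\|e\|_{L^3}^3$.

Let $v$ solve $-\Delta v+qv=0$ in $W=D_j\cup D_j'$, with boundary value $f(x)$ over $x\in\Sigma$. Then $\|v\|_{H^1(W)}^2\le C\eta\|e\|_{L^3}^3$. For $t$ between $h_j(x)$ and $h_j'(x)$, the Cauchy–Schwarz inequality along the normal segment gives
$$|v(x,t)-f(x)|\le|e(x)|^{1/2}k(x),\qquad\text{where }\|k\|_{L^2(\Sigma)}^2\le C\eta\|e\|^3_{L^3}. \tag{4.4}$$

Near $\overline W$ we have $(-\Delta+q)(u-u')=(q'-q)u'$, and $u-u'$ vanishes outside $W$. Testing with an extension of $v$ gives $\int_W(q'-q)u'v=0$. This means
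$$(q_j-q_0)\int(\chi_{D_j'}-\chi_{D_j})u'v=(q_j-q_j')\int_{D_j'}u'v .$$
We have $c\le u'\le C$ on $W$. By (4.4), the integral on the left is at least $(c-C\eta^{1/2})\|e\|_{L^3}^3$.

The function $|v|$ is subharmonic and $D_j'$ is uniformly $C^{2,\alpha}$. Hence, again by (4.4),
$$\|v\|_{L^1(D_j')}\le C\|v\|_{L^1(\partial D_j')}\le C\int_\Sigma\big(e^2+|e|^{1/2}k\big)\le C\|e\|_{L^3}^2 .$$
For small $\eta$ the claim follows. ∎

### 4.2. Two measurements

**Theorem 4.3.** Let $m_0\in\mathcal M_a$, and let $g_1\in X\setminus\{0\}$, with $g_1\ge0$ in setting (O). Then for $\mathbb P$-almost every $g_2$, the only medium $m\in\mathcal M_a$ satisfying
$$\Lambda(m)g_1=\Lambda(m_0)g_1\quad\text{and}\quad\Lambda(m)g_2=\Lambda(m_0)g_2$$
is $m=m_0$.

*Proof.* Put $T_m=\Lambda(m)-\Lambda(m_0)$, with singular values $s_i(m)$ as in Proposition 3.4. Let
$$\mathcal F=\{m\in\mathcal M_a\setminus\{m_0\}:T_mg_1=0\}.$$
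Call $\mathcal U\subset\mathcal F$ *negligible* if $\bigcup_{m\in\mathcal U}\ker T_m$ has outer measure zero. We cover $\mathcal F$ by countably many negligible sets.

*Step 1: a covering bound.* In a suitable orthonormal system, the coordinates of $T_mg_2$ are independent centered normal variables with standard deviations $s_i(m)$. Suppose that $\{T_m:m\in\mathcal U\}$ contains an $\varepsilon$-net of size $N$ for the norm of $\mathcal L(X)$. Then for all $n$ and $R$,
$$\mathbb P^*\Big(\{\|g_2\|\le R\}\cap\bigcup_{m\in\mathcal U}\ker T_m\Big)\le N\sup_{m\in\mathcal U}\Big(\frac{R\varepsilon}{s_n(m)}\Big)^n. \tag{4.5}$$

Consider first the media that have the same $J$ inclusions as $m_0$ but different values. By Proposition 3.4, they form a countable union of subsets of basic families on each of which $s_{2J+1}$ is bounded below. By (2.3), these subsets have nets of size $C\varepsilon^{-2J}$. Letting $\varepsilon\to0$ in (4.5) with $n=2J+1$ shows that they are negligible.

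*Step 2: decomposition of the remaining media.* On an analytic surface $\Sigma_j$, let $\phi_i$ be orthonormal Laplace–Beltrami eigenfunctions with eigenvalues $\lambda_i^2$. Let $\Pi_\lambda$ be the projection onto those with $\lambda_i\le\lambda$. We use two classical facts. For analytic $h$, the norm $\|(1-\Pi_\lambda)h\|_{H^1}$ decays exponentially in $\lambda$ [24]. For $\lambda\ge1$ one has [15, Section 17.5]
$$\sum_{\lambda_i\le\lambda}\big(\lambda^2|\phi_i(x)|^2+|\nabla\phi_i(x)|^2\big)\le C\lambda^{d+1}. \tag{4.6}$$
By the first fact and Proposition 3.4, the remaining media are covered by countably many sets $\mathcal F'\subset\mathcal F$ of the following kind. Each lies in one basic family, and for some $M$ all its members satisfy
$$s_i(m)\ge e^{-Mi^{1/(d-1)}},\qquad\|(1-\Pi_\lambda)h_j\|_{H^1}\le Me^{-\lambda/M}$$
for all $i$, all $\lambda$ and all scattering $j$.

Since $\mathcal F'$ is a separable metric space, it suffices to find a negligible neighborhood $\mathcal U\subset\mathcal F'$ of each $m_*\in\mathcal F'$. For small $\varepsilon$, put
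$$\lambda=M|\log\varepsilon|,\qquad n=\Big\lfloor\Big(\frac{|\log\varepsilon|}{3M}\Big)^{d-1}\Big\rfloor .$$
Then $s_n\ge\varepsilon^{1/3}$ on $\mathcal F'$.

*Step 3: counting degrees of freedom.* Let $j$ be scattering, and let $b$ be as in Lemma 4.1 for the flux $g_1$. The function $b$ is analytic on the connected surface $\Sigma_j$. If $b\equiv0$, then $u^{g_1}_{m_*}$ is zero in that inclusion, or constant in setting (C). Unique continuation then gives $g_1=0$, which is excluded. Therefore the measure of $Z=\{|b|<\tau\}$ tends to zero with $\tau$.

Apply Lemma 4.1 with $\eta=\tau^4/2$. For $m,m'$ in a neighborhood $\mathcal U$ depending on $\tau$, we obtain
$$\|e\|_{H^1}^2\le\mathfrak a(e)+C_\tau|c_j-c_j'|^2,\qquad\mathfrak a(e):=2\int_Z|\nabla e|^2+C_\tau\|e\|_{L^2}^2. \tag{4.7}$$
By (4.6) and dyadic summation, the trace of $\mathfrak a$ on $\operatorname{ran}\Pi_\lambda$, relative to the $H^1$ inner product, satisfies
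$$\sum_{\lambda_i\le\lambda}\frac{2\int_Z|\nabla\phi_i|^2+C_\tau}{1+\lambda_i^2}\le C_0|Z|\lambda^{d-1}+o(\lambda^{d-1}).$$
Here $C_0$ depends only on $\Sigma_j$.

Let $Q_j$ be the $H^1$-orthogonal projection onto the eigenvectors of this restricted form with eigenvalue at least $1/4$. Its rank is at most four times the trace. Decompose
$$e=Q_je+(\Pi_\lambda-Q_j)e+(1-\Pi_\lambda)e .$$
This gives $\mathfrak a(e)^{1/2}\le C\|Q_je\|_{H^1}+\frac12\|e\|_{H^1}+C\varepsilon$. By (4.7),
$$\|e\|_{H^1}\le C\big(\|Q_je\|_{H^1}+|c_j-c_j'|+\varepsilon\big), \tag{4.8}$$
with $C$ independent of $\varepsilon$.

Absorbing inclusions occur only in (O). There $u_{m_*}^{g_1}>0$ in $\Omega$ by the maximum principle, so Lemma 4.2 applies after shrinking $\mathcal U$.

*Step 4: conclusion.* Let $\pi(m)$ consist of all values $c_j$ and of the vectors $Q_jh_j$ for scattering $j$. The ratio $\lambda^{d-1}/n$ is bounded in terms of $M$ and $d$. We can therefore fix $\tau$, and with it $\mathcal U$, such that $\pi$ takes values in a Euclidean space of dimension at most $n/4$ for all small $\varepsilon$.

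The set $\pi(\mathcal U)$ lies in a ball of fixed radius. By (2.3), (4.8) and Lemma 4.2,
$$\|T_m-T_{m'}\|\le C|\pi(m)-\pi(m')|+C\varepsilon\quad\text{on }\mathcal U.$$
So there is a $C\varepsilon$-net with at most $(C/\varepsilon)^{n/4}$ elements. The right-hand side of (4.5) is then at most
$$(C/\varepsilon)^{n/4}(CR\varepsilon^{2/3})^n,$$
which tends to zero with $\varepsilon$. Thus $\mathcal U$ is negligible. ∎

### 4.3. Finitely many measurements without analyticity

**Theorem 4.4.** Let $\mathcal B\subset\mathcal M$ be a bounded class, and let $g_1,g_2,\dots$ have dense span in $X$. There is $N$ such that for all $m,m'\in\mathcal B$,
$$\Lambda(m)g_i=\Lambda(m')g_i\ \text{ for }i=1,\dots,N\quad\text{implies}\quad m=m'.$$

*Proof.* Otherwise, for every $N$ there are $m_N\ne m_N'$ in $\mathcal B$ with the same first $N$ measurements. Along a subsequence both converge, and the two limits have the same Neumann-to-Dirichlet operator. By Proposition 3.4, they are the same medium $m_*$. We may therefore work in one basic family.

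We may also assume that $m_N$ and $m_N'$ differ in a fixed inclusion $j$. Replace all other inclusions of $m_N'$ by those of $m_N$. By (4.1) the solutions can be patched together, so the first $N$ measurements do not change.

Let $e_N$ and $\dot c_N$ be the differences of the $j$-th graph functions and values. Put $\delta_N=\|e_N\|_{L^2}+|\dot c_N|>0$. Along a subsequence,
$$(e_N,\dot c_N)/\delta_N\rightharpoonup(e,\dot\sigma,\dot q)\quad\text{in }L^2(\Sigma_j)\times\mathbb R^2 .$$

*The limit is not zero.* Suppose that the inclusion is scattering. By Corollary 3.2 and compactness, the normal derivatives $b_i$ belonging to finitely many of the $g_i$ have no common zero. Summing Lemma 4.1 over these fluxes gives $\|e_N\|_{H^1}\le C\delta_N$, so the convergence is strong. If the inclusion is absorbing, some finite combination of the $g_i$ produces a solution that is positive on its closure. Lemma 4.2 then gives $\delta_N\le C|\dot c_N|$.

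*The limit is zero.* Take $g,g'$ in the span of the $g_i$. For large $N$, the left side of (2.1) vanishes for the pair $m_N,m_N'$. Divide by $\delta_N$ and let $N\to\infty$. Between the two interfaces, one gradient tends to its exterior limit and the other to its interior limit. With $D_j,\sigma_j,q_j$ now referring to $m_*$, we obtain
$$\int_{\partial D_j}\tilde e\,\big[(\sigma_j-1)(\nabla_Tu\cdot\nabla_Tv+\sigma_j\partial_\nu u\,\partial_\nu v)+(q_j-q_0)uv\big]+\int_{D_j}(\dot\sigma\nabla u\cdot\nabla v+\dot q\,uv)=0. \tag{4.9}$$
Here $u,v$ are the restrictions of $u_{m_*}^g,u_{m_*}^{g'}$ to $D_j$, the symbol $\nabla_T$ is the tangential gradient, and $\tilde e$ is $e$ times a positive Jacobian factor. By Corollary 3.2, (4.9) holds for all solutions $u,v$ of $-\sigma_j\Delta u+q_ju=0$ near $\overline{D_j}$.

Let $x_0$ be a Lebesgue point of $\tilde e$, and let $\Phi_r$ be the fundamental solution with pole $x_0+r\nu(x_0)$. On $\overline{D_j}$,
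$$r^{d-1}|\nabla\Phi_r|^2\asymp r^{d-1}(r+|x-x_0|)^{2-2d},\qquad\Phi_r^2\le C(r+|x-x_0|)|\nabla\Phi_r|^2 .$$
As $r\to0$, the first expression concentrates at $x_0$ and has mass comparable to one on $\partial D_j$. Its integral over $D_j$ tends to zero.

If $\sigma_j\ne1$, insert $u=v=\Phi_r$ in (4.9). If $\sigma_j=1$, so that $\dot\sigma=0$, insert $u=v=\partial_l\Phi_r$ and sum over $l$. In both cases, multiplying by $r^{d-1}$ and letting $r\to0$ gives $\tilde e(x_0)=0$. Hence $e=0$.

It remains that $\dot\sigma\|\nabla u\|^2_{L^2(D_j)}+\dot q\|u\|^2_{L^2(D_j)}=0$ for all solutions $u$. The ratio of the two norms is unbounded on this infinite-dimensional space, so $\dot\sigma=\dot q=0$. This is a contradiction. ∎

**Remark 4.5.** For $\Gamma=\partial\Omega$, the unpenalized Kohn–Vogelius functional of [19] vanishes exactly when the measurements match. With the fluxes and classes of Theorem 4.3 or 4.4, the true medium is therefore its only global minimizer, also when the jump sets vary.

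## 5. Non-uniqueness for one measurement

We now work in setting (C), with $\mathbb R^2=\mathbb C$ and a known inclusion conductivity $k>0$, $k\ne1$. We join two domains, which are exchanged by $z\mapsto-z$, through a thin bridge that breaks this symmetry. We then adjust the shape so that the field far away is still exactly symmetric.

Put
$$\mu=\frac{1-k}{1+k},\qquad A\xi=\xi+\mu\bar\xi,\qquad\mathcal A\psi(w)=\psi(w)+\mu\,\overline{\psi(1/\bar w)}.$$
The real-linear map $A$ preserves orientation. If $\psi$ is holomorphic near an arc of the unit circle, then so is $\mathcal A\psi$, and $\mathcal A\psi=A\circ\psi$ on that arc.

### 5.1. A solvability condition

For $1/4<a<1/2$, the polynomial $P(w)=i(w+aw^2)$ is a conformal embedding of the closed unit disc $\overline{\mathbb D}$. Its tangent field is $\tau=iwP'$. The height
$$y(\theta)=\operatorname{Im}P(e^{i\theta})=\cos\theta+a\cos2\theta$$
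is maximal at $\theta=0$. It has two nondegenerate minima, at $\theta_0\in(0,\pi)$ and $2\pi-\theta_0$, where $\cos\theta_0=-1/(4a)$. At these two *tips*, $\operatorname{Re}P$ equals $-l$ and $l$ respectively, with $l=\frac12\sin\theta_0$.

The function
$$\mathcal A\tau=iw(\mathcal AP)'=-w^{-2}(2aw^4+w^3+\mu w+2a\mu)$$
has winding number one on the circle. So it has three zeros $w_1,w_2,w_3$ in $\mathbb D\setminus\{0\}$. We fix $a$ such that they are simple. This excludes only finitely many $a$, since the discriminant of the quartic is a nonzero polynomial in $a$.

Fix paths $\gamma_j$ from $1$ to $w_j$ that otherwise lie in $\mathbb D\setminus\{0\}$. Put
$$\mathcal L\psi=(\mathcal A\psi(w_j))_{j=1}^3\in\mathbb C^3,$$
where $\mathcal A\psi$ is continued along $\gamma_j$. Let $\mathcal P$ be the space of complex polynomials of degree at most two. Finally, put
$$\ell_\theta(w)=\log\frac{1-e^{-i\theta}w}{2},\qquad0<\theta<2\pi .$$

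**Lemma 5.1.** The space $\mathcal L\mathcal P$ is the kernel of a nonzero real-linear functional $\mathfrak n:\mathbb C^3\to\mathbb R$. The function $\Theta(\theta)=\mathfrak n(\mathcal L\ell_\theta)$ satisfies $\Theta(2\pi-\theta)=\Theta(\theta)$ and $\Theta'=\lambda y'$, where $\lambda$ is continuous and nowhere zero.

*Proof.* Let $p=e^{i\theta}$, $c\in\mathbb C$, $\dot P\in\mathcal P$ and $\psi=\dot P+c\,iw/(p-w)$. Suppose that $\mathcal L\psi=0$. Then
$$S=\mathcal A\psi/\mathcal A\tau\quad\text{and}\quad W=\psi-S\tau$$
are holomorphic near $\overline{\mathbb D}$, apart from at most a simple pole at $p$. On the circle,
$$AW=S\,A\tau-A(S\tau)=2i\mu(\operatorname{Im}S)\bar\tau .$$
So $W$ is a real multiple of $A^{-1}(i\bar\tau)$, which has winding number $-1$. Hence there is $H$, holomorphic near $\overline{\mathbb D}$, such that $wWe^{-H}$ is real on the circle. By reflection, this function is rational, has at most one simple pole, and vanishes at $0$ and $\infty$. Thus $W=0$, and $S$ is real on the circle. It follows that
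$$\psi=\Big(r_0-ir_1\frac{p+w}{p-w}\Big)\tau,\qquad r_0,r_1\in\mathbb R,\qquad c=-2r_1\tau(p).$$
Conversely, each such function has the assumed form and satisfies $\mathcal L\psi=0$.

Taking $c=0$ shows that $\mathcal L|_{\mathcal P}$ has kernel $\mathbb R\tau$, so its range is a real hyperplane. The functional $c\mapsto\mathfrak n\mathcal L(c\,iw/(p-w))$ has kernel exactly $\mathbb R\tau(p)$. It therefore equals $\lambda(\theta)\operatorname{Im}(\bar c\,\tau(p))$ with $\lambda$ continuous and nonzero. Since $\partial_\theta\ell_\theta=iw/(p-w)$ and $\operatorname{Im}\tau(p)=y'(\theta)$, we get $\Theta'=\lambda y'$.

The involution $\psi(w)\mapsto-\overline{\psi(\bar w)}$ commutes with $\mathcal A$, preserves $\mathcal P$, and sends $iw/(p-w)$ to $iw/(\bar p-w)$. The set $\{w_j\}$ is invariant under conjugation. The induced involution of $\mathbb C^3$ thus preserves $\ker\mathfrak n$, which gives $\Theta'(2\pi-\theta)=\pm\Theta'(\theta)$ with a fixed sign. The sign is negative, because $y'$ is odd and $\lambda$ does not change sign. Integration from $\pi$ proves the symmetry of $\Theta$. ∎

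By the lemma, $\Theta$ has strict extrema of the same type and value at the two tips. So there are $\theta_1^*<\theta_0$ and $\theta_2^*<2\pi-\theta_0$, arbitrarily close to the respective tips, with
$$\Theta(\theta_1^*)=\Theta(\theta_2^*),\qquad\Theta'(\theta_1^*)\ne0,\qquad y'(\theta_i^*)<0. \tag{5.1}$$
Let $P_0=P+\xi_0$, where $\operatorname{Re}\xi_0=l/2$ and $\operatorname{Im}\xi_0$ is chosen to make
$$L=P_0(e^{i\theta_1^*})+P_0(e^{i\theta_2^*})$$
real. Then $L$ is close to $l$. Put $U=P_0(\mathbb D)$, and let $I$ be the horizontal segment from $-P_0(e^{i\theta_2^*})$ to $P_0(e^{i\theta_1^*})$.

In the limit where the $\theta_i^*$ reach the tips, $\overline U$ lies in the closed upper half-plane and touches the real axis only at $-l/2$ and $3l/2$. In this limit $I=[-3l/2,-l/2]$. Near each tip, $U$ lies above a strictly convex graph, and $P_0(e^{i\theta_i^*})$ is to the left of the tip.

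We may therefore fix the $\theta_i^*$ so that $\overline U$ and $-\overline U$ are disjoint, $I$ meets them only at its endpoints, and $I\cap(-I)=\emptyset$.

### 5.2. Construction of the bridge

Let $P_1,P_2\in\mathcal P$ be close to $P_0$, let $p_i=e^{i\theta_i}$ with $\theta_i$ close to $\theta_i^*$, and let $\varepsilon>0$. Let $\mathbb H$ be the right half-plane, with $\infty$ included in $\overline{\mathbb H}$. Define
$$\beta_i(s)=P_i\Big(p_i\frac{1-s}{1+s}\Big)-\varepsilon\log(1+s),\qquad t=\exp\Big(-\frac{\operatorname{Re}(P_1(p_1)+P_2(p_2))}{\varepsilon}\Big),$$
$$\psi_1(s)=\beta_1(s)+\varepsilon\log s-\beta_2(t/s)+\beta_2(0).$$
Define $\psi_2$ by exchanging the indices. Explicitly,
$$\psi_1(s)=P_1\Big(p_1\frac{1-s}{1+s}\Big)-P_2\Big(p_2\frac{s-t}{s+t}\Big)+P_2(p_2)+\varepsilon\log\frac{s+t}{s+1}. \tag{5.2}$$
Thus $\psi_i$ is holomorphic near $\overline{\mathbb H}$.

We also regard $\psi_i$ as a function of $w=p_i(1-s)/(1+s)$. The reflection in the definition of $\mathcal A$ then corresponds to $s\mapsto-\bar s$. Near the paths $\gamma_j$ and their reflections,
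$$\psi_i=P_i+\varepsilon\ell_{\theta_i}+O(t).$$
Let $\mathbf v_i\in\mathbb C^3$ consist of the critical values of $\mathcal A\psi_i$ at its critical points near $w_1,w_2,w_3$, obtained by continuation along the $\gamma_j$.

**Lemma 5.2.** For small $\varepsilon>0$, the parameters can be chosen such that $P_i\to P_0$ and $\theta_i\to\theta_i^*$ as $\varepsilon\to0$, and
$$\mathbf v_1=\mathbf v_2,\qquad\psi_2(t/s)=-\psi_1(s). \tag{5.3}$$

*Proof.* Set $t=0$ for $\varepsilon\le0$. Then the $\mathbf v_i$ depend smoothly on all parameters. Take $P_1=P_0+\varepsilon\dot P$, $P_2=P_0$ and $\theta_2=\theta_2^*$. The function $(\mathbf v_1-\mathbf v_2)/\varepsilon$ is smooth, and at $\varepsilon=0$ it equals
$$\mathcal L(\dot P+\ell_{\theta_1}-\ell_{\theta_2^*}).$$
By Lemma 5.1 and (5.1), this vanishes for $\theta_1=\theta_1^*$ and some $\dot P$, and its derivative in $(\dot P,\theta_1)$ is onto. The implicit function theorem gives $\mathbf v_1=\mathbf v_2$.

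By construction,
$$\psi_1(s)+\psi_2(t/s)=i\operatorname{Im}(P_1(p_1)+P_2(p_2)),$$
and this tends to zero. Add the same small imaginary constant to $P_1$ and $P_2$ to make it vanish. This changes neither $t$ nor $\mathbf v_1-\mathbf v_2$. ∎

**Lemma 5.3.** For small $\varepsilon$, the map $\psi=\psi_1$ is a conformal embedding of $\overline{\mathbb H}$. The domains $U_\varepsilon=\psi(\mathbb H)$ are uniformly bounded, $\chi_{U_\varepsilon}\to\chi_{U\cup(-U)}$ almost everywhere, and $U_\varepsilon\ne-U_\varepsilon$.

*Proof.* We have $\operatorname{Re}\beta_i'(0)\to-2y'(\theta_i^*)>0$. Fix $r,c,C>0$ such that $4Cr<L/2$ and, for small $\varepsilon$,
$$\operatorname{Re}\beta_i'\ge c,\qquad|\beta_i'|\le C\qquad\text{on }|s|\le r .$$
Take $s_1,s_2$ in the neck $\{s\in\overline{\mathbb H}:t/r\le|s|\le r\}$. By (5.3), we may assume that $|s_1s_2|\ge t$. The difference quotient, understood as the derivative if $s_1=s_2$, is
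$$\frac{\psi(s_1)-\psi(s_2)}{s_1-s_2}=B_1+\varepsilon Q+\frac{t}{s_1s_2}B_2,\qquad Q=\frac{\log s_1-\log s_2}{s_1-s_2}.$$
Here $B_i$ is an average of $\beta_i'$, $\operatorname{Re}Q\ge0$, and $|Q|\ge1/\max_i|s_i|$. The quotient is nonzero in each of the following three cases.

* If $|s_1s_2|\ge2Ct/c$, its real part is at least $c/2$.
* If $\max_i|s_i|\le\varepsilon/(3C)$, then $\varepsilon|Q|\ge3C$.
* Otherwise, $\varepsilon\big|\log|s_1/s_2|\big|\ge L-o(1)$, while the other terms in $\psi(s_1)-\psi(s_2)$ total at most $4Cr$.

So $\psi$ embeds the neck.

For fixed $\rho>0$, on $|s|\ge\rho$ the map $\psi$ converges in $C^1$ to the conformal parametrization of $\overline U$. On $|t/s|\ge\rho$ it converges, in the variable $t/s$, to that of $-\overline U$. The remaining points are mapped to within $O(\rho)+o(1)$ of $I$.

Suppose that distinct points had the same image along a sequence $\varepsilon\to0$. If these images accumulate on $I$, both points eventually lie in the neck. Otherwise, both lie in the same end piece for some fixed $\rho$. Either case is impossible.

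The same description gives the boundedness and the convergence of the domains. Finally, $\psi(\sqrt t)$ tends to the midpoint of $I$, which stays away from $-U_\varepsilon$. ∎

### 5.3. The counterexample

**Proposition 5.4.** There are an analytic Jordan domain $D\ne-D$ and a quasiconformal map $F$ of the plane, holomorphic outside $\overline D$, such that
$$\nabla\cdot\big((1+(k-1)\chi_D)\nabla\operatorname{Re}F\big)=0\quad\text{in }\mathbb C,$$
and $F(z)=-F(-z)=z+O(1/z)$ for large $|z|$.

*Proof.* Put $U_0=U\cup(-U)$. For $\varepsilon\ge0$, let $G_\varepsilon(\zeta)=\zeta+O(1/\zeta)$ be the principal homeomorphic solution of
$$\bar\partial G_\varepsilon=-\mu\,\chi_{A(U_\varepsilon)}\,\partial G_\varepsilon .$$
Principal solutions exist, are unique, and converge uniformly when the coefficients converge almost everywhere with uniformly bounded supports and dilatations [8, Chapter 5]. Hence $G_\varepsilon\to G_0$, and $G_0$ is odd.

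Put $F_\varepsilon=G_\varepsilon^{-1}$ and $D_\varepsilon=G_\varepsilon(A(U_\varepsilon))$. In $D_\varepsilon$, the function $A^{-1}\circ F_\varepsilon$ is holomorphic. It follows that $\nabla\operatorname{Im}F_\varepsilon$ is the rotation by $\pi/2$ of $(1+(k-1)\chi_{D_\varepsilon})\nabla\operatorname{Re}F_\varepsilon$. This proves the conductivity equation.

*Continuation of the exterior field.* The map $\phi_\varepsilon=G_\varepsilon\circ A\circ\psi$ is conformal from $\mathbb H$ onto $D_\varepsilon$. It extends across the boundary as $G_\varepsilon\circ\mathcal A\psi$. The extension is injective, and holomorphic by Morera's theorem. So $\partial D_\varepsilon$ is an analytic Jordan curve, and the exterior function $F_\varepsilon$ continues analytically into $D_\varepsilon$ as $(\mathcal A\psi)\circ\phi_\varepsilon^{-1}$.

By (5.2), this continuation has a rational derivative and equals
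$$f_\varepsilon(z)=z+\sum_{i=1}^2\Big(\frac{a_i}{z-z_i}+\frac{b_i}{(z-z_i)^2}\Big)-\mu\varepsilon\log\frac{z-z_1}{z-z_2}, \tag{5.4}$$
where $z_1=\phi_\varepsilon(1)$ and $z_2=\phi_\varepsilon(t)$.

The same reasoning applies to the two components of $D_0$, parametrized by $\pm\phi_0$ with $\phi_0=G_0\circ A\circ P_0$. It gives an odd rational function $f_0$ of the form (5.4), with $b_i\ne0$ and six simple critical points $\pm\phi_0(w_j)$. The conformal maps converge locally uniformly in each of the two disc variables. Hence the parameters $(z_i,a_i,b_i)$ of $f_\varepsilon$ converge to those of $f_0$.

*Critical values determine the field.* Join $\infty$ to $\phi_0(w_j)$ by the image under $G_0\circ A$ of the vertical ray above $P_0(1)$, followed by $\phi_0\circ\gamma_j$. Use the negatives of these paths for the other three critical points. For functions of the form (5.4) close to $f_0$, these paths fix branches of the logarithm, and thereby six critical values.

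At $f_0$, the derivative of the critical values with respect to the six complex parameters is invertible. Indeed, a variation $\dot f$ in its kernel vanishes at the six critical points and at $\infty$, but has at most six poles counted with multiplicity. So $\dot f=0$, and the variation of the parameters vanishes because $b_i\ne0$. By the inverse function theorem, for each small $\varepsilon$ the critical values determine the parameters within a fixed neighborhood.

*Symmetry.* The vertical rays above $\psi_1|_{w=1}$ and below $-\psi_2|_{w=1}$ lie outside $U_\varepsilon$. The paths built from them for $\varepsilon>0$ converge to the paths just fixed, and so define the same branches. By (5.3), the critical values of $f_\varepsilon$ are therefore
$$(\mathbf v_1,-\mathbf v_2)=(\mathbf v_1,-\mathbf v_1).$$
The function $-f_\varepsilon(-z)$ is also of the form (5.4), with the same $\varepsilon$. It is close to $f_0$ and has the same critical values. Thus $F_\varepsilon(z)=-F_\varepsilon(-z)$ for large $|z|$.

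If $D_\varepsilon=-D_\varepsilon$, this identity would extend to the whole exterior and give $U_\varepsilon=-U_\varepsilon$. That contradicts Lemma 5.3. ∎

**Theorem 5.5.** Let $\Omega\subset\mathbb R^2$ be as in Section 2, let $k>0$ with $k\ne1$, and let $g\in L^2(\partial\Omega)$ be any nonzero current with mean zero. There are Jordan domains $D_+\ne D_-$, compactly contained in $\Omega$ and with real-analytic boundaries, such that the conductivities $1+(k-1)\chi_{D_\pm}$ produce the same voltage on all of $\partial\Omega$ for the current $g$.

*Proof.* Let $H$ be harmonic in $\Omega$ with flux $g$. Place the origin at a point where $\nabla H\ne0$, and normalize $H(0)=0$. Near a small disc $\overline{B_{2r}}\subset\Omega$ we have $H=\operatorname{Re}\varphi_0$, with $\varphi_0$ univalent and $\varphi_0(0)=0$.

Take $F$ and $D$ from Proposition 5.4, and put $F^\delta(\xi)=\delta F(\xi/\delta)$. Let $\varphi$ range over a small closed ball about $\varphi_0$ in the space of bounded holomorphic functions on $B_{2r}$. Then $\varphi$ is univalent on $B_r$, and $\varphi(B_{r/2})$ contains a fixed disc about $0$. Moreover, $|\varphi|$ is bounded below on the annulus $r/2<|z|<2r$.

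For small $\delta$, take the Laurent decomposition on this annulus,
$$F^\delta\circ\varphi-\varphi=T_+\varphi+T_-\varphi .$$
Here $T_+\varphi$ is holomorphic in $B_{2r}$, while $T_-\varphi$ is holomorphic outside $\overline{B_{r/2}}$ and vanishes at $\infty$.

The function $\operatorname{Re}T_-\varphi$ has zero total flux through $\partial\Omega$. Let $H_\varphi$ be harmonic in $\Omega$ with flux $-\partial_\nu\operatorname{Re}T_-\varphi$ and $H_\varphi(0)=0$. On $B_{2r}$, write $H_\varphi=\operatorname{Re}N\varphi$, with $N\varphi$ holomorphic and $N\varphi(0)=0$.

The maps $T_\pm$ and $N$ have size and Lipschitz constant $O(\delta^2)$ in the supremum norm. The contraction principle therefore gives a solution of
$$\varphi=\varphi_0+N\varphi-T_+\varphi .$$
The function $u=H+H_\varphi+\operatorname{Re}T_-\varphi$ is harmonic in $\Omega\setminus\overline{B_{r/2}}$ and has flux $g$. On the annulus,
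$$u=\operatorname{Re}F^\delta(\varphi)=-\operatorname{Re}F^\delta(-\varphi).$$
Extend $u$ into $B_r$ by either of these two expressions. The conductivity equation is conformally invariant, so the two extensions are solutions for the inclusions
$$D_\pm=(\varphi|_{B_r})^{-1}(\pm\delta D).$$
These inclusions are different, and the Cauchy data on $\partial\Omega$ coincide. ∎

## 6. Conclusion

Inclusions of arbitrary smooth shape, together with their diffusion and absorption values, are determined by finitely many local measurements under a priori bounds. When the scattering interfaces are analytic, two measurements suffice almost surely and no bounds are needed. In the planar conductivity problem no single current determines all analytic Jordan domains, so the second flux in Theorem 4.3 cannot be omitted in general.

The results have the following limits. The inclusions are not nested. The exceptional null set in Theorem 4.3 depends on the true medium, and the number $N$ in Theorem 4.4 is not explicit. We do not know whether Theorem 4.3 holds without analyticity. The counterexample is planar and non-convex, so the one-measurement problem for convex inclusions, and in higher dimensions, is not decided here.

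## References

[1] S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, *Comm. Pure Appl. Math.* 17 (1964).

[2] G. S. Alberti, D. Poletti, S. Sanna, M. Santacesaria, Analytic inverse problems with finitely many random measurements, arXiv:2608.14324.

[3] G. S. Alberti, M. Santacesaria, Calderón's inverse problem with a finite number of measurements, *Forum Math. Sigma* 7 (2019).

[4] G. Alessandrini, V. Isakov, Analyticity and uniqueness for the inverse conductivity problem, *Rend. Istit. Mat. Univ. Trieste* 28 (1996).

[5] G. Alessandrini, V. Isakov, J. Powell, Local uniqueness in the inverse conductivity problem with one measurement, *Trans. Amer. Math. Soc.* 347 (1995).

[6] G. Alessandrini, L. Rondi, E. Rosset, S. Vessella, The stability for the Cauchy problem for elliptic equations, *Inverse Problems* 25 (2009).

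[7] S. R. Arridge, W. R. B. Lionheart, Nonuniqueness in diffusion-based optical tomography, *Opt. Lett.* 23 (1998).

[8] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

[9] B. Barceló, E. Fabes, J. K. Seo, The inverse conductivity problem with one measurement: uniqueness for convex polyhedra, *Proc. Amer. Math. Soc.* 122 (1994).

[10] H. Bellout, A. Friedman, V. Isakov, Stability for an inverse problem in potential theory, *Trans. Amer. Math. Soc.* 332 (1992).

[11] A. Friedman, V. Isakov, On the uniqueness in the inverse conductivity problem with one measurement, *Indiana Univ. Math. J.* 38 (1989).

[12] B. Gebauer, Localized potentials in electrical impedance tomography, *Inverse Probl. Imaging* 2 (2008).

[13] B. Harrach, On uniqueness in diffuse optical tomography, *Inverse Problems* 25 (2009).

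[14] B. Harrach, Identifying piecewise polynomial conductivities with a single boundary measurement, arXiv:2612.09272.

[15] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[16] V. Isakov, On uniqueness of recovery of a discontinuous conductivity coefficient, *Comm. Pure Appl. Math.* 41 (1988).

[17] V. Isakov, *Inverse Source Problems*, American Mathematical Society, 1990.

[18] H. Kang, J. K. Seo, Inverse conductivity problem with one measurement: uniqueness of balls in $\mathbb R^3$, *SIAM J. Appl. Math.* 59 (1999).

[19] H. Meftahi, Uniqueness, Lipschitz stability and reconstruction for the inverse optical tomography problem, arXiv:2006.12299.

[20] C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.

[21] A. Rüland, M. Salo, Quantitative Runge approximation and inverse problems, *Int. Math. Res. Not.* (2019).

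[22] M. Sakai, A moment problem on Jordan domains, *Proc. Amer. Math. Soc.* 70 (1978).

[23] T. Sauer, J. A. Yorke, M. Casdagli, Embedology, *J. Stat. Phys.* 65 (1991).

[24] R. T. Seeley, Eigenfunction expansions of analytic functions, *Proc. Amer. Math. Soc.* 21 (1969).

[25] J. K. Seo, On the uniqueness in the inverse conductivity problem, *J. Fourier Anal. Appl.* 2 (1996).

[26] C.-H. Tsou, On the stability of inverse conductivity problem for polyhedral inclusions under a single measurement, arXiv:2605.17484.

[27] A. N. Varchenko, P. I. Etingof, *Why the Boundary of a Round Drop Becomes a Curve of Order Four*, American Mathematical Society, 1992.

[28] Inverse problems with a single random measurement, preprint, arXiv:2612.13517.
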